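\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\gm}{\gamma}
\newcommand{\lgl}{\langle}
\newcommand{\rgl}{\rangle}

\begin{document}

\begin{center}
{\Large\bf Rigorous bounds on the ground state of a hard-sphere Bose gas at finite gas parameter}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The ground-state energy per atom of hard spheres of diameter $a_s$ and mass $m$ is proved to exceed $(2\pi\hbar^2\rho a_s/m)(1+\sqrt{\rho a_s^3})$ at every density $\rho$, for any number of atoms and any container. The mean-field energy is thus a strict lower bound at all gas parameters. This improves Dyson's lower bound by a factor of more than fourteen. The proof uses the time that a Brownian particle needs to escape from the cage formed by the other atoms, and it involves no small parameter. An explicit upper bound on the energy and an inequality between the energy and the condensate depletion are also derived.
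\end{abstract}

\section{Introduction}

Hard spheres are the simplest model that connects dilute Bose gases with liquid helium [1-3]. Their ground state depends only on the gas parameter $\gm=\rho^{1/3}a_s$. For small $\gm$, the energy per atom in units of $\hbar^2/2ma_s^2$ follows the Lee-Huang-Yang formula [2]
\be\label{lhy}
E_0\simeq4\pi\gm^3\left(1+\frac{128}{15\sqrt\pi}\,\gm^{3/2}\right).
\ee
For finite $\gm$, up to freezing near $\gm=0.65$, it is known from Monte Carlo calculations [3-5].

Several analytic schemes address the finite values of $\gm$. Yukalov and Yukalova [6] combined a self-consistent mean-field theory with an extrapolation procedure, and obtained an energy and a condensate fraction close to the Monte Carlo data. Pad\'e extrapolations [7] and closed integral equations [8,9] have a similar aim. These schemes rest on uncontrolled approximations. At a given finite $\gm$, they do not establish even the sign of the correction to the mean-field value $4\pi\gm^3$.

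Rigorous results are precise only in the dilute limit. Lieb and Yngvason [10] proved that $E_0\ge4\pi\gm^3(1-CY^{1/17})$, where $Y=4\pi\gm^3/3$. With the quoted constant $C=8.9$ [11], this is positive only for $Y<10^{-16}$. Formula (\ref{lhy}) is now a theorem for hard spheres, the lower bound being due to Fournais and Solovej [12] and the upper bound to Basti et al.\ [13,14]. Condensation at sufficiently small $\gm$ is the subject of the preprint [15]. These works require $\gm$ to lie below an unspecified threshold. At the densities of gases and liquids, the best explicit bounds known to us remain those of Dyson [16], as quoted in Ref.\ [11],
\be\label{dyson}
\frac{1}{10\sqrt2}\le\frac{E_0}{4\pi\gm^3}\le\frac{1+2Y^{1/3}}{(1-Y^{1/3})^2}\;.
\ee
The Lieb-Thirring inequality of Ref.\ [17] holds at all densities, but with a much smaller constant.

In this paper we prove that $E_0>4\pi\gm^3(1+\gm^{3/2})$ for all $\gm$. This follows from a sharper closed formula, Eq.\ (\ref{main}), which is our main result. We also improve the upper bound in Eq.\ (\ref{dyson}) and bound the condensate fraction from above.

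\section{Effective potential}

We set $\hbar^2/2m=a_s=1$. Let $N$ spheres lie in a bounded open container $\Lambda\subset\mathbb R^3$ of volume $V$. The gas parameter and the packing fraction are given by
\be
\gm^3=\rho=\frac NV\;,\qquad \eta=\frac{\pi\gm^3}{6}<1\;.
\ee
Let $\Omega$ be the set of points whose distance from the complement of $\Lambda$ exceeds $1/2$. A configuration $X=(x_1,\dots,x_N)$ is admissible if all $x_i\in\Omega$ and $|x_i-x_j|>1$ for $i\ne j$. The ground-state energy is
\be
E=NE_0=\inf_\Psi\sum_{i=1}^N\int|\nabla_i\Psi|^2\,dX\;,
\ee
where $\Psi$ is normalized, smooth, and compactly supported in the admissible set. The infimum is the same with or without Bose symmetry [11].

Following Dyson [16], we bound the kinetic energy of each atom with the others held fixed. Let $B_j$ be the closed ball of radius one around $x_j$. Atom $i$ moves in the open set
\be
D_i=\Omega\setminus\bigcup_{j\ne i}B_j\;.
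\ee
Consider Brownian motion with generator $\nabla^2$, and write $\lgl\cdot\rgl_x$ for the average over paths starting at $x$. Let $\tau_i$ be the exit time from $D_i$, and $\sigma_i$ the first time the path is in $B_i$. We use only standard facts of potential theory [18].

The mean exit time $T_i(x)=\lgl\tau_i\rgl_x$ is positive and smooth in $D_i$, and satisfies $-\nabla^2T_i=1$. For any smooth $\psi$ with compact support in $D_i$, integration by parts gives
\be\label{barta}
\int|\nabla\psi|^2=\int T_i^2\left|\nabla\frac{\psi}{T_i}\right|^2+\int\frac{|\psi|^2}{T_i}\ge\int\frac{|\psi|^2}{T_i}\;.
\ee
This is Barta's argument [19] applied to the torsion function. The inequality is known in that setting [20], and $1/T_i$ is the effective potential of the landscape theory of localization [21]. The new ingredient is the estimate of the sum of these potentials over all atoms, given in the next section.

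Define the cage radius of atom $i$ by
\be
R_i^2=6\,T_i(x_i)\;.
\ee
If $D_i$ is a ball centered at $x_i$, then $R_i$ is its radius. We apply Eq.\ (\ref{barta}) to $\Psi$ as a function of $x_i$, integrate over the other positions, and sum over $i$. This yields
\be\label{classical}
E\ge\inf_X\sum_{i=1}^N\frac{6}{R_i^2}\;,
\ee
with the infimum taken over admissible configurations.

\section{Volume per atom}

We now show that an atom with a large cage radius uses up a large part of the container. Fix an admissible $X$, and let $U=\Omega\setminus\bigcup_jB_j$ be the free region. For $x\in U$, let $h_i(x)$ be the probability that $\sigma_i<\tau_i$ for a path starting at $x$. Such a path reaches $B_i$ strictly before any other ball. The events for different $i$ are therefore disjoint, and $\sum_ih_i\le1$. The cells
$$
C_i=\{y\in\Lambda:\ |y-x_i|<1,\ \ |y-x_i|<|y-x_j|\ \text{for all } j\ne i\}
$$
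are disjoint from each other and from $U$. Hence
\be\label{budget}
\sum_{i=1}^Nv_i\le V\;,\qquad v_i\equiv|C_i|+\int_Uh_i\;.
\ee

To estimate one $v_i$, place the origin at $x_i$ and drop the index. Note that $U=D\setminus B$. Let $W$ be the point where a path starting at the origin leaves $D$. Optional stopping gives
\be\label{moments}
\lgl W\rgl_0=0\;,\qquad\lgl|W|^2\rgl_0=6\lgl\tau\rgl_0=R^2\;.
\ee
We bound both terms of $v$ through the distribution of $|W|$.

Consider first the free region. The Green function of $D$ with pole at the origin is
$$
g(y)=\frac1{4\pi}\left(\frac1{|y|}-\left\lgl\frac1{|W-y|}\right\rgl_0\right)\qquad(y\in D)\;.
$$
By Eq.\ (\ref{moments}), $\lgl|W-y|^2\rgl_0=R^2+|y|^2$. Jensen's inequality then gives
\be
4\pi g(y)\le k\equiv1-\frac1{\sqrt{1+R^2}}\qquad(y\in D,\ |y|=1)\;.
\ee
The pole lies inside $B$. By the symmetry of the Green function and the strong Markov property, $g(x)$ for $x\in U$ is the average of $g$ at the point where the path from $x$ hits $B$, paths that leave $D$ first contributing zero. Therefore
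\be\label{gh}
4\pi g\le kh\qquad\text{in }U\;.
\ee
The integral of $g$ over $U$ is the mean time spent outside $B$ before the exit from $D$. Put $\chi(r)=0$ for $r\le1$ and $\chi(r)=r^2-3+2/r$ for $r\ge1$. This function is continuously differentiable, and its Laplacian is $0$ for $r<1$ and $6$ for $r>1$. Dynkin's formula gives $\int_Ug=\lgl\chi(|W|)\rgl_0/6$, so that
\be\label{free}
\int_Uh\ge\frac{2\pi}{3k}\,\lgl\chi(|W|)\rgl_0\;.
\ee

Consider next the cell $C$. It contains all points with $|y|<1/2$. Suppose that $y=b\,n$ is not in $C$, where $n$ is a unit vector and $1/2<b<1$. The point $z=(2b-1)n$ is at distance $1-b<1/2$ from $y$. There are two possibilities. If $y\notin\Lambda$, then $z\notin\Omega$. If $|y-x_j|\le b$ for another atom $j$, then $|z-x_j|\le1$. In both cases $z\notin D$.

The fraction of the sphere of radius $b$ lying in $C$ is thus at least the fraction of the sphere of radius $2b-1$ lying in $D$. The latter fraction is at least the probability that $|W|>2b-1$. Indeed, Brownian motion from the origin first meets that sphere at a uniformly distributed point, and this point belongs to $D$ whenever $|W|>2b-1$. Integrating over $b$, we obtain
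\be\label{cell}
|C|\ge4\pi\int_0^1b^2\,{\rm Prob}\,(|W|>2b-1)\,db=\frac\pi6\left\lgl(1+\min\{|W|,1\})^3\right\rgl_0\;.
\ee

Equations (\ref{free}) and (\ref{cell}) combine into
\be\label{Phi}
v\ge\frac{2\pi}3\,\lgl\Phi(|W|)\rgl_0\;,\qquad\Phi(r)\equiv\frac14(1+\min\{r,1\})^3+\frac{\chi(r)}k\;.
\ee
Since we know the mean of $|W|^2$, we look for a minorant of $\Phi$ that is affine in $r^2$. Choose $r_0>1$ such that
\be\label{cond}
1-\frac1{r_0}\ge\frac{7k}{12}\;,
\ee
and set
$$
M(r)=2-\frac3k\left(1-\frac1{r_0}\right)+\frac{r^2}k\left(1-\frac1{r_0^3}\right).
$$
For $r\ge1$, the inequality between arithmetic and geometric means gives
$$
k\,[\Phi(r)-M(r)]=\frac2r+\frac{r^2}{r_0^3}-\frac3{r_0}\ge0\;.
$$
In particular $M(1)\le2$, while condition (\ref{cond}) says that $M(0)\le1/4$. Hence, for $r\le1$,
$$
M(r)\le\frac{1+7r^2}4=\Phi(r)-\frac{r(1-r)(3-r)}4\le\Phi(r)\;.
$$
Thus $\Phi\ge M$ everywhere, and $\lgl\Phi(|W|)\rgl_0\ge M(R)$.

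If $R\ge3/2$, then $\sqrt{1+R^2}\le R+1/3$, so that $k\le(3R-2)/(3R+1)$. We take $r_0=R$. Condition (\ref{cond}) follows from $15R^2-10R-12\ge0$, and
$$
M(R)=2+\frac{\chi(R)}k\ge2+\frac{3R+1}{3R-2}\,\chi(R)=R^2+R-\frac12+\frac{(R-2)^2}{2R(3R-2)}\;.
$$

If $R\le3/2$, then $k\le1-2/\sqrt{13}$, so that $\xi\equiv7k/12<0.26$. We take $1/r_0=1-\xi$. Since $3-3\xi+\xi^2>2.287>16/7$,
$$
M(R)=\frac14+\frac7{12}\,(3-3\xi+\xi^2)\,R^2\ge\frac14+\frac43R^2\;.
$$

We have proved that, for every atom of every admissible configuration,
\be\label{lemma}
v_i\ge\frac{2\pi}3\,f(R_i)\;,\qquad
f(R)\equiv\begin{cases}\frac14+\frac43R^2&(R\le\frac32)\;,\\[1mm] R^2+R-\frac12&(R\ge\frac32)\;.\end{cases}
\ee

\section{Ground-state energy}

As a function of $1/R^2$, each branch of $f$ is convex and decreasing. The branches have the same value $13/4$ and the same slope $-27/4$ at $1/R^2=4/9$, so $f$ is convex in this variable throughout. Let $1/R_X^2$ be the arithmetic mean of the $1/R_i^2$. Equations (\ref{budget}) and (\ref{lemma}) give
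$$
f(R_X)\le\frac1N\sum_if(R_i)\le\frac{3V}{2\pi N}=\frac1{4\eta}\;.
$$
Hence $R_X\le R_*$, where $f(R_*)=1/4\eta$, and Eq.\ (\ref{classical}) gives $E_0\ge6/R_*^2$. Solving for $R_*$ and using $24\eta=4\pi\gm^3$, we reach the main result.

{\it For every number of atoms, every container, and every density,}
\be\label{main}
E_0\ge4\pi\gm^3\,y(\eta)\;,\qquad
y(\eta)\equiv\begin{cases}\left(\sqrt{1+3\eta}-\sqrt\eta\,\right)^{-2}&(\eta\le\frac1{13})\;,\\[2mm] \dfrac4{3(1-\eta)}&(\eta\ge\frac1{13})\;.\end{cases}
\ee
{\it In particular,}
\be\label{simple}
E_0>4\pi\gm^3\left(1+\gm^{3/2}\right).
\ee

To deduce Eq.\ (\ref{simple}), put $s=\sqrt\eta$ and note that $\gm^{3/2}<7s/5$. On the first branch,
$$
y=\frac{f(R_*)}{R_*^2}=1+\frac1{R_*}-\frac1{2R_*^2}\;,\qquad\frac1{R_*}=2s\sqrt y\le\frac23\;.
$$
Thus $y\ge1$ and $1/R_*\ge2s$. It follows that $y\ge1+2s(1-s)>1+7s/5$, because $s<0.3$. On the second branch we need $(1-s^2)(1+7s/5)<4/3$. By the tangent inequality $s^3\ge0.48s-0.128$, the left side is at most $1.1792+0.728s-s^2<1.32$.

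We now pass to the homogeneous gas in a periodic cube of side $L$, with $N,L\to\infty$ and $N/L^3\to\gm^3$. Limiting statements refer to any subsequence along which the quantities involved converge.

The bounds carry over by a standard cutoff. Take a function of one coordinate that equals one on an interval of length $L-\ell$ and falls to zero as a quarter period of a cosine over a length $\ell$ at each end. Let $q$ be its product over the three coordinates. The squares of the periodic translates of $q$ sum to one. Multiplying a periodic state by $\prod_iq(x_i)$ therefore preserves its norm and adds at most $3\pi^2/4\ell^2$ to the energy per atom. The new state fits into a cubic container of side $L+\ell+2$. Taking $\ell=\sqrt L$ proves Eq.\ (\ref{main}), and hence Eq.\ (\ref{simple}), in the thermodynamic limit.

For an upper bound, we add atoms to the periodic cube one at a time. We use Dyson's nearest-neighbor factor [16], but multiply it by the exact ground state $\Psi_n$ of the $n$ atoms already present. Let $E^{(n)}$ be the energy of that state. Define $b$ by $4\pi b^3/3=V/n$, and suppose that $b>1$. We take the Wigner-Seitz function, familiar from the constrained variational method [22],
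$$
\varphi(r)=\frac{b\sin\lambda(r-1)}{r\sin\lambda(b-1)}\qquad(1\le r\le b)\;,
$$
with $\varphi=0$ for $r<1$ and $\varphi=1$ for $r>b$. Here $\theta=\lambda(b-1)\in(0,\pi/2)$ solves $\theta\cot\theta=1-1/b$, so that $\varphi'(b)=0$. The function $\varphi$ is nondecreasing and satisfies $-\nabla^2\varphi=\lambda^2\varphi$ for $1<r<b$. Integration by parts gives
$$
\int_{\mathbb R^3}\left[\varphi'^2+\lambda^2(1-\varphi^2)\right]=\lambda^2\,\frac Vn\;,
$$
where the integrand is nonnegative.

Let $d$ be the distance from the new atom $x$ to its nearest neighbor. The integral over the cube of the same integrand, evaluated at $d$, is at most $n$ times this value. Therefore $\int\varphi'(d)^2dx\le\lambda^2\int\varphi(d)^2dx$ for all positions of the $n$ atoms. The squared gradient of $\varphi(d)$ with respect to all $n+1$ positions is $2\varphi'(d)^2$ almost everywhere. The trial function $\Psi_n\varphi(d)$ and the eigenvalue equation for $\Psi_n$ then give
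$$
E^{(n+1)}-E^{(n)}\le\frac{2\int\Psi_n^2\,\varphi'(d)^2}{\int\Psi_n^2\,\varphi(d)^2}\le2\lambda^2\le\frac6{b(b-1)^2}\;,
$$
where the last step uses $\theta\cot\theta\le1-\theta^2/3$.

Put $u=Y^{1/3}<1$, so that $1/b=u(n/N)^{1/3}$. We sum over $n$, starting from $E^{(1)}=0$, and bound the sum by an integral:
$$
\frac{E_0}{4\pi\gm^3}\le6\int_0^1\frac{t^5\,dt}{(1-ut)^2}=\sum_{j=0}^\infty\frac{6(j+1)}{j+6}\,u^j\;.
$$
The ratio of successive coefficients is $[j+1+5/(j+7)]/(j+1)\le(j+12/7)/(j+1)$. Comparison with the binomial series yields
\be\label{upper}
E_0\le\frac{4\pi\gm^3}{(1-Y^{1/3})^{12/7}}\qquad(Y<1)\;.
\ee
This lies below the upper bound (\ref{dyson}) for all $0<Y<1$.

Table 1 compares the bounds with the published Monte Carlo energies [4]. The lower bound is within $3\%$ of them at $\gm^3=10^{-4}$ and within $8\%$ at $\gm=0.1$. Near freezing it gives $28\%$ of the energy, against $1.3\%$ for Dyson's bound.

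\begin{table}[ht]
\centering
\begin{tabular}{ccccccc}
\hline
$\gm^3$&$\gm$&Dyson, lower&Eq.\ (\ref{main})&Monte Carlo&Eq.\ (\ref{upper})&Dyson, upper\\
\hline
$10^{-4}$&0.046&0.07&1.014&1.043&1.143&1.35\\
$10^{-3}$&0.100&0.07&1.045&1.133&1.352&1.88\\
$10^{-2}$&0.215&0.07&1.142&1.429&2.08&3.98\\
0.05&0.368&0.07&1.30&2.13&4.69&13.3\\
0.1&0.464&0.07&1.39&2.89&10.7&39.4\\
0.244&0.625&0.07&1.52&5.4&--&--\\
\hline
\end{tabular}
\caption{The ratio $E_0/4\pi\gm^3$. The Monte Carlo column is converted from Table I of Ref.\ [4]. The other columns are values of the closed formulas.}
\end{table}

As $\gm\to0$, we have $y\simeq1+\sqrt{2\pi/3}\,\gm^{3/2}$. The correction has the sign and the order of that in Eq.\ (\ref{lhy}), with the coefficient $1.45$ in place of $4.81$. In this limit, therefore, the theorems of Refs.\ [12,14] are sharper than our bounds.

\section{Condensate fraction}

The same comparison of a Green function with hitting probabilities restricts the condensate. We stay in the periodic cube, so that $\Omega$ is now the whole torus. Let $\Psi$ be any normalized symmetric state with energy per atom $E_0$ and zero-momentum fraction
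$$
n_0=\frac1V\int\left|\int\Psi\,dx_1\right|^2dx_2\cdots dx_N\;.
$$
By density, it suffices to treat smooth $\Psi$ supported in the admissible set.

Fix $\kappa>0$, and let $S_i(x)=1-\lgl e^{-\kappa^2\tau_i}\rgl_x$. This function vanishes outside $D_i$. Inside, it is positive and satisfies $(-\nabla^2+\kappa^2)S_i=\kappa^2$. As in Eq.\ (\ref{barta}), and by the Cauchy-Schwarz inequality,
$$
\int\left(|\nabla\psi|^2+\kappa^2|\psi|^2\right)\ge\kappa^2\int\frac{|\psi|^2}{S_i}\;,\qquad
\left|\int\psi\right|^2\le\int S_i\,\int\frac{|\psi|^2}{S_i}\;.
$$
Put $p_i=S_i(x_i)$ and $\mu_i=V^{-1}\int(1-S_i)$, and let a bar denote the average with weight $|\Psi|^2$. The first inequality gives
\be\label{first}
E_0+\kappa^2\ge\frac{\kappa^2}N\sum_i\overline{1/p_i}\;.
\ee
Subtracting $\kappa^2/V$ times the second inequality from the first gives
\be\label{second}
E_0+\kappa^2(1-n_0)\ge\frac{\kappa^2}N\sum_i\overline{\mu_i/p_i}\;.
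\ee

Let $\sigma=\min_j\sigma_j$ and $\mu=V^{-1}\int\lgl e^{-\kappa^2\sigma}\rgl_x\,dx$. Since $e^{-\kappa^2\sigma}\le e^{-\kappa^2\tau_i}+e^{-\kappa^2\sigma_i}$, a sum over the periodic images of $B_i$ shows that
\be\label{mu}
\mu_i\ge\mu-\frac cV\;,\qquad c\equiv\int_{\mathbb R^3}\min\left\{1,\frac{e^{-\kappa(|x|-1)}}{|x|}\right\}dx<\infty\;.
\ee
On the whole torus, define $H_i(x)=\lgl e^{-\kappa^2\sigma_i}\,{\bf 1}(\sigma_i<\tau_i)\rgl_x$. It equals one on $B_i\cap D_i$. As before, the events are disjoint, so that $\sum_i\int H_i\le\mu V$.

Let $g_i$ be the Dirichlet Green function of $-\nabla^2+\kappa^2$ in $D_i$ with pole $x_i$. Then $p_i=\kappa^2\int g_i$. This function is bounded by the Green function of the torus. Hence $g_i\le G(r)+\delta_L$ in $B_i$, where $r=|x-x_i|$, $G(r)=e^{-\kappa r}/4\pi r$, and $\delta_L\to0$ as $L\to\infty$, independently of $X$. Put $G_L=G(1)+\delta_L$. The argument leading to Eq.\ (\ref{gh}) gives $g_i\le G_LH_i$ outside $B_i$. Thus, everywhere,
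$$
g_i\le G_LH_i+[G(r)-G(1)]\,{\bf 1}(r<1)\;.
$$
We integrate and average over $i$. With $p=N^{-1}\sum_ip_i$, the result is
\be\label{p}
p\le\frac{\kappa^2G_L\,\mu}{\rho}+\zeta\;,\qquad\zeta\equiv1-\left(1+\kappa+\frac{\kappa^2}3\right)e^{-\kappa}>0\;.
\ee
Using Eqs.\ (\ref{mu}) and (\ref{p}), together with $N^{-1}\sum_i1/p_i\ge1/p$, we find
$$
\frac{\kappa^2}N\sum_i\frac{\mu_i}{p_i}\ge\frac\rho{G_L}-\left(\frac{\rho\zeta}{G_L}+\frac{\kappa^2c}V\right)\frac1N\sum_i\frac1{p_i}\;.
$$
We insert this into Eq.\ (\ref{second}), bound the last sum by Eq.\ (\ref{first}), and let $L\to\infty$. This gives the following relation.

{\it In the thermodynamic limit, for every density and every $\kappa>0$, states of finite energy per atom satisfy}
\be\label{depl}
1-n_0\ge\frac{4\pi\gm^3}3+\frac{4\pi\gm^3}{\kappa^2}\left[\,1+\kappa-\frac{E_0}{4\pi\gm^3}-A(\kappa)E_0\right],
\ee
{\it where} $A(\kappa)=(e^\kappa-1-\kappa-\kappa^2/3)/\kappa^2$.

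The function $A$ is positive and increasing, and $A(1)<2/5$. For any $\varepsilon$ with $E_0/4\pi\gm^3-1+2E_0/5\le\varepsilon\le1/2$, the choice $\kappa=2\varepsilon$ gives
\be\label{product}
1-n_0\ge\frac{4\pi\gm^3}3+\frac{\pi\gm^3}\varepsilon\;.
\ee
An energy close to the mean-field value therefore forces a depletion.

Inserting the upper bound (\ref{upper}) makes these estimates explicit for the ground state. Equation (\ref{product}) gives $1-n_0>0.012$ at $\gm=0.1$. Equation (\ref{depl}) with $\kappa=2$ gives $1-n_0>0.064$ at $\gm^3=10^{-2}$. The elementary free-volume estimate $1-n_0\ge\eta$, in the spirit of Penrose and Onsager [23], gives only $0.0005$ and $0.005$. At liquid densities, however, Eq.\ (\ref{depl}) is no longer useful.

For small $\gm$, we may instead use the theorem of Ref.\ [14], which states that $E_0/4\pi\gm^3\le1+128\gm^{3/2}/15\sqrt\pi+o(\gm^{3/2})$. Equation (\ref{product}) then gives
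$$
\liminf_{\gm\to0}\frac{1-n_0}{\gm^{3/2}}\ge\frac{15\pi^{3/2}}{128}\approx0.65\;.
$$
This has the order of the Bogolubov depletion [1], whose coefficient is $8/3\sqrt\pi\approx1.50$.

\section{Conclusion}

We have proved that the energy of hard spheres exceeds its mean-field value by a relative amount of at least $\sqrt{\rho a_s^3}$, at every density and for finite as well as infinite systems. The reason is that the volume of the container can be shared among the atoms according to which of them a Brownian path meets first. An atom with a small effective potential needs a large share. No condensate, cell localization, or expansion is assumed, so the bound covers the gas, the liquid, and the solid alike.

The extrapolation formulas of Ref.\ [6] remain closer to the Monte Carlo data than our bounds. What Eqs.\ (\ref{main}), (\ref{upper}), and (\ref{depl}) add is proven control of the energy and of the condensate fraction at finite gas parameter. The present argument does not reach the Lee-Huang-Yang coefficient, does not reproduce the divergence of the energy at close packing, and gives no lower bound on the condensate fraction.

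\end{document}
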